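\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}

\title[Contractive Riesz projections]{Contractive Riesz projections:\\
critical exponents and centered determinant covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $1<q\le\infty$, we prove that the Riesz projection maps $L^q$
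contractively into $L^{4(1-1/q)}$. On the circle the exponent is optimal,
and this establishes the conjecture of Brevig, Ortega-Cerd\`a, Seip and
Zhao. The inequality holds for all maximal subdiagonal algebras in finite
tracial von Neumann algebras. Its proof rests on a centered form of Long's
determinant-covariance inequality, obtained by integrating a nonnegative
logarithmic defect against the measure of a Pick function, and on a second
determinant comparison for accretive elements. On the $d$-torus, the
critical exponent conjectured by Brevig, Llinares and Seip is correct for
$d\le2$ and too small for every $d\ge3$ and $q>2$. For each $q>2$, the
critical exponent exceeds $2$ by a quantity of exact order $d^{-1/2}$,
where the conjectured order was $d^{-1}$.
\end{abstract}
\maketitle

\section{Introduction}
In this paper traces and Haar measures have total mass one, and $q'$ is
the exponent conjugate to $q$. Let $P^{(d)}$ be the Riesz projection on
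$\T^d$, which keeps the frequencies with nonnegative coordinates. For
$2d/(d+1)<q\le\infty$ we compare its critical exponent
\[
 \pp_d(q)=\sup\{p>0:\ \|P^{(d)}f\|_p\le\|f\|_q\text{ for all }f\in L^q(\T^d)\}
\]
with the $d$th iterate of the map $q\mapsto4(1-1/q)$, namely
\[
 \fa_d(q)=2+\frac{2(q-2)}{d(q-2)+2},\qquad \fa_d(\infty)=2+\frac2d.
\]
Three theorems follow: the contractive inequality, the trace estimate
behind it, and the behavior of $\pp_d$ in every dimension.

Marzo--Seip \cite{MS} proved $\pp_1(\infty)=4$, and with it the dual
inequality at $q=4/3$. Brevig--Ortega-Cerd\`a--Seip--Zhao \cite{BOSZ}
showed that $\pp_1\le\fa_1$ and conjectured equality.
Brevig--Llinares--Seip \cite{BLS} treated the limiting case $q=1$, in
which the geometric mean replaces the norm on the left. They extended the
conjecture to $\pp_d=\fa_d$ and showed that the case $d=1$ implies the
case $d=2$. Theirs is the most recent account known to us; it leaves the
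circle problem open except at $q=1,4/3,2,\infty$. Interpolation between
these points gives smaller exponents than $\fa_1$. In high dimensions,
Marzo--Seip obtained $\pp_d(\infty)\ge2+2/(2^d-1)$, and
Konyagin--Queff\'elec--Saksman--Seip \cite{KQSS} proved
$\pp_d(\infty)\to2$.

Our method comes from the problem with equal exponents.
Hollenbeck--Verbitsky \cite{HV} found the scalar norm $\csc(\pi/p)$, using
a subharmonic function of the product of the analytic part and the
conjugated remainder. Long \cite{Long} obtained the same bound for
subdiagonal algebras by integrating nonnegative logarithmic determinant
defects. We adapt both determinant comparisons of
\cite[Section~5]{Long} so that they become exact, to second order, at the
identity. This is what a contractive inequality requires.

\subsection{Contractive Riesz bounds in finite tracial algebras}
Let $\M$ be a von Neumann algebra with a faithful normal tracial state
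$\tau$, and write $\|x\|_p=(\tau|x|^p)^{1/p}$ for $0<p<\infty$. Let
$\B\subset\M$ be a maximal subdiagonal algebra \cite{Arveson}. Thus $\B$
is a unital weak-star closed subalgebra, $\B+\B^*$ is weak-star dense, and
the trace-preserving expectation $\Phi$ onto $\B\cap\B^*$ is
multiplicative on $\B$. Put $\B_0=\B\cap\ker\Phi$. The Riesz projection is
determined by
\[
 P(U+Y)=U,\qquad U\in\B,\quad Y\in\B_0^*.
\]
The circle corresponds to $\M=L^\infty(\T)$ and $\B=H^\infty$.

\begin{theorem}\label{thm:main}
Let $1<q\le\infty$ and $p=4(1-1/q)$. For every such algebra,
\begin{equation}\label{eq:main}
 \|Pf\|_p\le\|f\|_q,\qquad f\in L^q(\M).
\end{equation}
On the circle, \eqref{eq:main} fails for every larger $p$.
\end{theorem}

The theorem includes matrix-valued functions on the circle. It also
shows that triangular truncation of $n\times n$ matrices has norm
$n^{1/p-1/q}$ between the unnormalized Schatten classes with these
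exponents.

\paragraph{The centered covariance.}
Write $\Det x=\exp\tau(\log|x|)$ for the Fuglede--Kadison determinant.
The following estimate is responsible for the range $q>4/3$.

\begin{theorem}\label{thm:cov}
Suppose that $N\in\M$ satisfies
\begin{equation}\label{eq:jensen}
 \Det(1+\zeta N)\ge1\qquad(\zeta\in\C).
\end{equation}
Then, for $0<\beta<1$ and every positive invertible $D\in\M$,
\begin{equation}\label{eq:cov}
 |\tau(D^\beta N)|^2\le\frac{\beta}{1+\beta}
 \bigl(\tau D^{1+\beta}-(\tau D)^{1+\beta}\bigr)\,\tau(N^*D^{\beta-1}N).
\end{equation}
The coefficient $\beta/(1+\beta)$ is optimal already on the circle.
\end{theorem}

Under the same hypothesis, \cite[Theorem~1.2]{Long} has the factor
$\sin^2\frac{\pi\beta}{2(1+\beta)}\,\tau D^{1+\beta}$ in front of the last
trace. That factor stays positive as $D\to1$, while the one in
\eqref{eq:cov} vanishes quadratically. We use Long's defect, with different
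weights and with a Nevanlinna measure in place of a power measure.

\subsection{Critical exponents in several variables}

\begin{theorem}\label{thm:torus}
The critical exponents have the following properties.
\begin{enumerate}
\item[(i)] For $2d/(d+1)<q\le\infty$ one has $\pp_d(q)\ge\fa_d(q)$, with
equality for $d=1,2$. In particular, $\pp_2(\infty)=3$.
\item[(ii)] If $d\ge3$ and $2<q\le\infty$, then $\pp_d(q)>\fa_d(q)$.
\item[(iii)] There is an absolute constant $C$ such that, for $d\ge1$ and
$2<q\le\infty$,
\[
 \frac{1-2/q}{9\sqrt d}\le\pp_d(q)-2\le\frac{C}{\sqrt d}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Thus the conjectured formula of \cite{BLS} holds precisely in dimensions
one and two. For $d\ge3$ we determine the order of $\pp_d(q)-2$, but not
its value. Parts (ii) and (iii) use the remainders in the covariance
estimate, in addition to Theorem~\ref{thm:main}. In an individual
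subdiagonal algebra, such as $\B=\M$, an exponent larger than $4(1-1/q)$
may be admissible.
\end{remark}

Section~\ref{sec:det} proves the two determinant comparisons, which
involve no analytic structure. Section~\ref{sec:riesz} applies them for
$q>2$ and $q<4/3$, respectively, and obtains the remaining exponents by
duality. Section~\ref{sec:torus} proves Theorem~\ref{thm:torus}. The facts
used about finite algebras are listed in Appendix~\ref{app}.

\section{Determinant comparisons in finite algebras}\label{sec:det}
In the first three subsections, fix $0<\beta<1$ and put
\[
 s=1+\beta,\qquad \gamma=\frac{1-\beta}2,\qquad
 \xi_*=\gamma^{2/s},\qquad \xi_0=(1-\beta)^{1/\beta}.
\]
Note that $1-\gamma=\beta+\gamma=s/2$. We have $\xi_*<\xi_0<1$. Indeed,
the first inequality is equivalent to
$(1-\beta)\log(1-\beta)>-\beta\log4$, and the left side of this is at
least $-\beta$. With principal powers, define
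\[
 X(\zeta)=\frac\beta s(\zeta-\zeta^\gamma),\qquad
 X'(\zeta)=\frac\beta s(1-\gamma\zeta^{-s/2}),\qquad t_*=-X(\xi_*)>0.
\]
The function $X$ maps $(\xi_*,\infty)$ increasingly onto $(-t_*,\infty)$,
and $X(1)=0$.

\subsection{A Pick function and its measure}
The inversion in the next proof is modeled on the subordination
arguments of free probability; compare \cite{Biane}.

\begin{lemma}\label{lem:pick}
There is a positive measure $\nu$ on $[t_*,\infty)$, with
$\int t^{-2}d\nu=1$, such that for $\xi>\xi_*$ and $x=X(\xi)$,
\begin{equation}\label{eq:moments}
 \int\frac{d\nu(t)}{(t+x)^2}=\xi^{\beta-1},\qquad
 \int\Bigl(\frac{t}{(t+x)^2}-\frac1t\Bigr)d\nu(t)=1-\xi^\beta.
\end{equation}
\end{lemma}
\begin{proof}
Let $\C_+$ be the upper half-plane. The set
\[
 \Omega=\{\zeta\in\C_+:\Ima X(\zeta)>0\}
 =\Bigl\{re^{i\theta}:0<\theta<\pi,\
 r^{s/2}>\frac{\sin\gamma\theta}{\sin\theta}\Bigr\}
\]
is connected. Concavity of the sine gives
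$\sin\gamma\theta\ge\gamma\sin\theta$, so $X'$ has no zero in $\Omega$.
Moreover, $\Ima X=0$ at the finite boundary points of $\Omega$, and
$|X(\zeta)|\to\infty$ as $|\zeta|\to\infty$. Hence $X:\Omega\to\C_+$ is a
proper local homeomorphism. It is therefore a covering, and so a
conformal bijection.

Define $\Gamma$ on $\C_+$ by
\begin{equation}\label{eq:Gamma}
 \Gamma(X(\zeta))=\frac{\zeta^\beta+\beta\zeta^{-\gamma}}s
 =\zeta^\beta-X(\zeta)\zeta^{\beta-1}.
\end{equation}
Differentiation gives $\Gamma'(X(\zeta))=\zeta^{\beta-1}$. For
$\zeta=re^{i\theta}\in\Omega$,
\[
 s\,r^\gamma\Ima\Gamma(X(\zeta))
 =r^{s/2}\sin\beta\theta-\beta\sin\gamma\theta
 \ge\beta(r^{s/2}\sin\theta-\sin\gamma\theta)>0.
\]
If $\xi>\xi_*$, then $X'(\xi)>0$, so the local inverse of $X$ at $\xi$
sends nearby points of $\C_+$ into $\Omega$. Thus $\Gamma$ continues
analytically across $(-t_*,\infty)$, where it is real and still given by
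\eqref{eq:Gamma}. In particular $\Gamma(0)=1$. The Nevanlinna
representation \cite[Chapter~II]{Donoghue} now reads
\[
 \Gamma(x)=1+cx+\int_{[t_*,\infty)}\Bigl(\frac1t-\frac1{t+x}\Bigr)d\nu(t),
 \qquad \nu\ge0,\quad\int t^{-2}d\nu<\infty.
\]
Here $c=\lim_{x\to\infty}\Gamma'(x)=0$. The two integrals in
\eqref{eq:moments} equal $\Gamma'(x)$ and $1-\Gamma(x)-x\Gamma'(x)$.
Formula \eqref{eq:Gamma} gives their values, and $\xi=1$ gives the
normalization.
\end{proof}

\subsection{The scalar remainder}
Put $\rho_t(\xi)=t^2/(t+X(\xi))^2$ for $\xi>\xi_*$, and define
\begin{align*}
 K(\xi)&=\int\bigl(\rho_t(\xi)-1-\log\rho_t(\xi)\bigr)\,d\nu(t)
 &&(\xi>\xi_*),\\
 E(\xi)&=\frac\beta s(\xi^s-1)-\beta(\xi-1),\qquad
 S(\xi)=(E-K)(\max\{\xi,\xi_0\})&&(\xi\ge0).
\end{align*}

\begin{lemma}\label{lem:scalar}
The function $S$ is continuous and nonnegative, it vanishes only at $1$,
and $S(\xi)/\xi^s$ has a positive limit at infinity. Moreover,
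\begin{equation}\label{eq:Kbound}
 K(\xi)\le3\beta^2\Bigl(\frac{\xi^s-1}s-(\xi-1)+(\sqrt\xi-1)^2\Bigr),
 \qquad\xi\ge1.
\end{equation}
\end{lemma}
\begin{proof}
Write $x=X(\xi)$. The derivative in $x$ of the integrand defining $K$ is
$4x(t+x)^{-2}-2x^2(t+x)^{-3}$. This is $O(t^{-2})$ locally uniformly in
$x$, so we may differentiate under the integral. Using
\eqref{eq:moments} and $2X'(\xi)=\beta+(1-\beta)x/\xi$, we obtain
\[
 K'(\xi)=4xX'(\xi)\xi^{\beta-1}-(1-\beta)x^2\xi^{\beta-2}
 =2\beta x\xi^{\beta-1}+(1-\beta)x^2\xi^{\beta-2}.
\]
Set $y=\xi^{-s/2}$ and $\kappa=2\beta/s\in(0,1)$. Then
$x=\kappa\xi(1-y)/2$, and
\begin{equation}\label{eq:derivatives}
 K'(\xi)=\beta\xi^\beta\Bigl(\kappa(1-y)
 +\frac{\kappa(1-\kappa)}2(1-y)^2\Bigr),\qquad
 E'(\xi)=\beta\xi^\beta(1-y^\kappa).
\end{equation}
The first bracket is the quadratic Taylor polynomial of $1-y^\kappa$ at
$y=1$. Consequently
\[
 (E-K)'(\xi)=\beta\xi^\beta\,\frac{\kappa(1-\kappa)(2-\kappa)}2
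 \int_y^1(v-y)^2v^{\kappa-3}\,dv.
\]
This has the sign of $\xi-1$, and its quotient by $\xi^\beta$ has a
positive limit at infinity. Since $E(1)=K(1)=0$, the assertions about $S$
follow.

For $\xi\ge1$ we have $0\le1-y\le s(1-\xi^{-1/2})$, so
\eqref{eq:derivatives} gives
\[
 K'(\xi)\le3\beta^2\xi^\beta(1-\xi^{-1/2})
 \le3\beta^2\bigl((\xi^\beta-1)+(1-\xi^{-1/2})\bigr).
\]
Integration proves \eqref{eq:Kbound}.
\end{proof}

\subsection{Centered covariance and its residual}

\begin{proposition}\label{prop:cov}
Let $N$ satisfy \eqref{eq:jensen}, and let $D\in\M$ be positive and
invertible. If $D\ge\xi_0$, then
\begin{equation}\label{eq:covK}
 2\Rea\tau(D^\beta N)\le\tau(N^*D^{\beta-1}N)+\tau K(D).
\end{equation}
Without this restriction,
\begin{equation}\label{eq:covE}
 2\Rea\tau(D^\beta N)\le\tau(N^*D^{\beta-1}N)+\tau E(D)-\tau S(D).
\end{equation}
\end{proposition}
\begin{proof}
Since $\log\Det(1+\zeta N)=\Rea(\zeta\tau N)+O(|\zeta|^2)$, the hypothesis
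implies $\tau N=0$. Assume $D\ge\xi_0$. For $t\ge t_*$ put
$T_t=(1+N/t)^*\rho_t(D)(1+N/t)$. As in the proof of
\cite[Theorem~1.2]{Long}, consider the defect
\[
 \mathcal R_t=\bigl(\tau T_t-1-\log\Det T_t\bigr)+2\log\Det(1+N/t).
\]
Both summands are finite and nonnegative, by \eqref{eq:jensen} and
$\log v\le v-1$. Multiplicativity of the determinant and $\tau N=0$ give
\[
 \mathcal R_t=\tau\Bigl(N^*\frac{\rho_t(D)}{t^2}N\Bigr)
 +2\Rea\tau\Bigl(\frac{\rho_t(D)-1}tN\Bigr)
 +\tau\bigl(\rho_t(D)-1-\log\rho_t(D)\bigr).
\]
On the spectrum of $D$, the three coefficient functions are bounded by a
constant multiple of $t^{-2}$, because $\xi_0>\xi_*$. We may therefore
integrate, and \eqref{eq:moments} yields the exact residual
\begin{equation}\label{eq:residual}
 \tau(N^*D^{\beta-1}N)-2\Rea\tau(D^\beta N)+\tau K(D)
 =\int\mathcal R_t\,d\nu(t)\ge0.
\end{equation}
This is \eqref{eq:covK}.

To treat the spectrum below $\xi_0$, introduce
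\[
 Q(\xi)=\begin{pmatrix}\xi^{\beta-1}&-\xi^\beta\\
 -\xi^\beta&E(\xi)\end{pmatrix},\qquad
 -Q'(\xi)=\begin{pmatrix}(1-\beta)\xi^{\beta-2}&\beta\xi^{\beta-1}\\
 \beta\xi^{\beta-1}&\beta(1-\xi^\beta)\end{pmatrix}.
\]
The last matrix has determinant $\beta\xi^{\beta-2}(1-\beta-\xi^\beta)$,
so it is positive semidefinite on $(0,\xi_0]$. Hence
$Q(D)\ge Q(\widetilde D)$ in $M_2(\M)$, where
$\widetilde D=\max\{D,\xi_0\}$. With $V$ the column having entries $N$ and
$1$, inequality \eqref{eq:covK} for $\widetilde D$ gives
\[
 \tau(V^*Q(D)V)\ge\tau(V^*Q(\widetilde D)V)
 \ge\tau\bigl((E-K)(\widetilde D)\bigr)=\tau S(D),
\]
which is \eqref{eq:covE}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
By homogeneity assume $\tau D=1$, so that
$\tau E(D)=\frac\beta s(\tau D^s-1)$. Apply \eqref{eq:covE} to $\zeta N$,
discard $S$, and optimize over $\zeta\in\C$. For optimality take $N=z$ and
$D=1+\varepsilon(z+\bar z)$ on the circle. Both sides of \eqref{eq:cov}
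are then $\beta^2\varepsilon^2+o(\varepsilon^2)$.
\end{proof}

\subsection{A comparison for accretive elements}
The next argument follows the scheme of \cite[Theorem~5.1]{Long}: one
compares determinants at every positive shift and then integrates in the
shift. The comparison at a fixed shift comes here from concavity.

\begin{proposition}\label{prop:accretive}
Let $h\in\M$ satisfy $g:=h+h^*-1\ge0$ and
\begin{equation}\label{eq:shift}
 \Det(\lambda+h)\le\lambda+\Rea\tau h\qquad(\lambda>0).
\end{equation}
Then, for $0<\sigma<1$,
\begin{equation}\label{eq:accretive}
 \frac{\tau|h|^{2\sigma}-1}{\sigma}\le\frac{\tau g^{1+\sigma}-1}{1+\sigma}.
\end{equation}
\end{proposition}
\begin{proof}
Expanding $|\lambda+h|^2$ gives the convex combination
\[
 \frac{|\lambda+h|^2}{(\lambda+1)^2}
 =\frac1{\lambda+1}\cdot\frac{\lambda+h^*h}{\lambda+1}
 +\frac\lambda{\lambda+1}\cdot\frac{\lambda+g}{\lambda+1}.
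\]
By operator concavity of the logarithm and \eqref{eq:shift},
\begin{align}
 \tau\log\frac{\lambda+h^*h}{\lambda+1}
 +\lambda\,\tau\log\frac{\lambda+g}{\lambda+1}
 &\le2(\lambda+1)\log\frac{\Det(\lambda+h)}{\lambda+1}\notag\\
 &\le2(\Rea\tau h-1)=\tau g-1.\label{eq:level}
\end{align}
Let $dm(\lambda)=\pi^{-1}\sin(\pi\sigma)\lambda^{\sigma-1}d\lambda$ on
$(0,\infty)$. For $x\ge0$,
\[
 \int\log\frac{\lambda+x}{\lambda+1}\,dm=\frac{x^\sigma-1}\sigma,\qquad
 \int\Bigl(x-1-\lambda\log\frac{\lambda+x}{\lambda+1}\Bigr)dm
 =\frac{x^{1+\sigma}-1}{1+\sigma}.
\]
To check these formulas, evaluate at $x=1$ and differentiate, using
$\int(\lambda+x)^{-1}dm=x^{\sigma-1}$. For bounded $x$ the integrands are
$O(1+|\log\lambda|)$ at zero and $O(1/\lambda)$ at infinity. Thus we may
integrate \eqref{eq:level} against $m$, which gives \eqref{eq:accretive}.
\end{proof}

\section{Analytic weights and the contractive Riesz theorem}\label{sec:riesz}
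Until the final density argument, $f=U+Y$ with $U\in\B$ and $Y\in\B_0^*$.
We use the notation
\[
 \phi_r(u)=\frac2r(u^r-1),\qquad u\ge0,\quad0<r<\infty.
\]

\subsection{Exponents above two}

\begin{proposition}\label{prop:high}
Let $2<q<\infty$, $\beta=1-2/q$, and $p=2+2\beta=4(1-1/q)$. With $G=UU^*$,
\begin{equation}\label{eq:weighted}
 \tau(G^\beta ff^*)\ge\tau\phi_p(|U|)+\beta\,\tau G+1-\beta+\tau S(G).
\end{equation}
Consequently $\tau\phi_p(|U|)\le\tau\phi_q(|f|)$ and $\|U\|_p\le\|f\|_q$.
\end{proposition}
\begin{proof}
The element $N=-U^*Y$ lies in $\B_0^*$, so it satisfies
\eqref{eq:jensen} by (A1) of Appendix~\ref{app}. Apply \eqref{eq:covE}
with $D=U^*U+\varepsilon$ and let $\varepsilon\downarrow0$. Since
$UD^{\beta-1}U^*\le G^\beta$ and $(U^*U)^\beta U^*=U^*G^\beta$, the result
is
\[
 2\Rea\tau(U^*G^\beta Y)+\tau(Y^*G^\beta Y)\ge\tau S(G)-\tau E(G).
\]
Adding $\tau(U^*G^\beta U)=\tau G^{1+\beta}$ gives \eqref{eq:weighted}.
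By the inequalities of H\"older and Young,
$\tau(G^\beta ff^*)\le\beta\,\tau G+(1-\beta)\tau|f|^q$. As
$1-\beta=2/q$, this proves $\tau\phi_p(|U|)\le\tau\phi_q(|f|)$. The norm
inequality follows on normalizing $\|f\|_q=1$.
\end{proof}

\subsection{Exponents below four thirds}
We combine Proposition~\ref{prop:accretive} with a weighted $L^2$
estimate. On the circle, the estimate \eqref{eq:twoweight} below is a
classical two-weight inequality of Cotlar--Sadosky type \cite{CS}.

\begin{proposition}\label{prop:low}
If $1<q<4/3$ and $p=4(1-1/q)$, then $\|U\|_p\le\|f\|_q$.
\end{proposition}
\begin{proof}
Assume $\|f\|_q=1$ and put $\sigma=2(q-1)/(2-q)\in(0,1)$. Then
\[
 \frac1p=\frac1{2\sigma}+\frac12,\qquad (2-q)(1+\sigma)=q.
\]
Take any $a\in\B$ such that $g=\Rea a$ is positive and invertible.
Subtracting $i\Ima\Phi a$, we may assume $\Phi a=\Phi g$. Set $h=(1+a)/2$.
For $\lambda\ge0$ and small $r>0$ we have
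$\|1-r(\lambda+h)\|_\infty<1$, so $(\lambda+h)^{-1}\in\B$. Applying (A1)
to $\lambda+h$ and to its inverse gives
\[
 \Det(\lambda+h)=\Det(\lambda+\Phi h)\le\lambda+\tau h.
\]
Thus Proposition~\ref{prop:accretive} applies to $h$.

Let $W=h^{-1}U\in\B$. Since $\tau(W^*Y)=0$ and $h+h^*=1+g$,
\[
 \tau\bigl(W^*(1+g)W\bigr)=2\Rea\tau(W^*U)=2\Rea\tau(W^*f)
 \le\tau(W^*gW)+\tau(f^*g^{-1}f).
\]
Hence
\begin{equation}\label{eq:twoweight}
 \|h^{-1}U\|_2^2\le\tau(f^*g^{-1}f).
\end{equation}
H\"older's inequality for $U=hW$, with \eqref{eq:accretive}, now gives
\begin{equation}\label{eq:lowbound}
 \|U\|_p^2\le
 \Bigl(\frac{1+\sigma\,\tau g^{1+\sigma}}{1+\sigma}\Bigr)^{1/\sigma}
 \tau(f^*g^{-1}f).
\end{equation}

Put $g_0=(ff^*)^{1-q/2}$. By (A3), for each $\varepsilon>0$ there are
admissible weights $g_n\ge\varepsilon$ converging to $g_0+\varepsilon$ in
$L^2$. Their inverses converge in $L^2$ by the resolvent identity. Since
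$1+\sigma<2$, it follows that \eqref{eq:lowbound} holds for
$g=g_0+\varepsilon$. Finally,
$\tau(f^*(g_0+\varepsilon)^{-1}f)\le\tau|f|^q=1$ and
$\tau g_0^{1+\sigma}=1$. Let $\varepsilon\downarrow0$.
\end{proof}

\subsection{Dual exponents and sharpness}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $f\in\B+\B_0^*$, the preceding propositions cover $2<q<\infty$ and
$1<q<4/3$. Continuity in the exponents adds $q=2$ and $q=4/3$. By (A2) and
$p\le q$, these inequalities extend to $L^q(\M)$. Letting $q\to\infty$
gives the case $f\in\M$. If $4/3<q<2$, then $2<p'<\infty$ and
$4(1-1/p')=q'$. Thus $P:L^{p'}\to L^{q'}$ is a contraction, and so is its
adjoint $P:L^q\to L^p$.

Sharpness is due to \cite{BOSZ}; we include a verification. For
$f=(1+\varepsilon z)(1+\varepsilon\bar z)^{2/q-1}$ one has
$\|f\|_q=(1+\varepsilon^2)^{1/q}$ and
$Pf=1+(2/q-1)\varepsilon^2+\varepsilon z$. Hence, for any finite $p>0$,
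\[
 \|Pf\|_p-\|f\|_q=\Bigl(\frac p4-1+\frac1q\Bigr)\varepsilon^2
 +O(\varepsilon^4).\qedhere
\]
\end{proof}

\section{Critical exponents on the torus}\label{sec:torus}
The four subsections together prove Theorem~\ref{thm:torus}. By Fej\'er
approximation, it suffices to prove contractive estimates for
trigonometric polynomials $f$. Put $f_0=f$, and let $f_k$ be the Riesz
projection of $f_{k-1}$ in the $k$th variable. Each step is an instance of
Section~\ref{sec:riesz}, with $\M=L^\infty(\T^d)$ and $\B$ the algebra of
functions analytic in that variable.

\subsection{Iteration and two variables}
Write $q_0=q$ and $q_k=\fa_k(q)=4(1-1/q_{k-1})$. The condition
$q>2d/(d+1)$ ensures that $q_k>1$ for $k<d$. Theorem~\ref{thm:main} gives
$\|f_k\|_{q_k}\le\|f_{k-1}\|_{q_{k-1}}$, and so $\pp_d(q)\ge\fa_d(q)$.

The upper bound $\pp_2(q)\le\fa_2(q)=4-q'$ is due to \cite{BLS}. It can be
checked as follows. Let $\omega=\sqrt2\Ima(z_1\bar z_2)$, so that
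$\int\omega^2=1$ and $\int\omega^4=3/2$. For $r>0$,
\begin{equation}\label{eq:expansion}
 \|1+i\varepsilon\omega\|_r=(1+\varepsilon^2)^{1/2}
 \Bigl(1+\frac{r-2}{16}\varepsilon^4+O(\varepsilon^6)\Bigr).
\end{equation}
Take $W=1+i\varepsilon\omega$ and $f=z_1z_2|W|^{q'-2}W$. Then
$P^{(2)}f=az_1z_2(1+i\eta\omega)$, where $a=\int|W|^{q'-2}$ and
$a\eta=\varepsilon\int\omega^2|W|^{q'-2}$. Thus
$\eta=\varepsilon+O(\varepsilon^3)$ and
$a(1+\varepsilon\eta)=\int|W|^{q'}=\|f\|_q\|W\|_{q'}$. Since
$(1+\varepsilon^2)(1+\eta^2)=(1+\varepsilon\eta)^2+O(\varepsilon^6)$,
formula \eqref{eq:expansion} gives
\[
 \frac{\|P^{(2)}f\|_p}{\|f\|_q}
 =\frac{\|1+i\eta\omega\|_p\|W\|_{q'}}{1+\varepsilon\eta}
 =1+\frac{p+q'-4}{16}\varepsilon^4+O(\varepsilon^6).
\]
This completes the proof of (i).

\subsection{Strict improvement in three variables}
The map $r\mapsto4(1-1/r)$ is strictly increasing, so it is enough to
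prove (ii) for $d=3$. Fix $2<q\le\infty$ and put $p=q_3$ and
$r=q_2=3-1/(q-1)$. Then $2<p<r\le3$. In this subsection constants may
depend on $q$.

Normalize $\|f\|_q=1$ and set $u_k=|f_k|$. If $q=\infty$, set instead
$u_0=1$, put $\phi_\infty(1)=0$, and omit the index $k=0$ in
\eqref{eq:tails} below. We shall bound the effect of increasing $p$ by a
small multiple of the deficit
\[
 \mathcal E=-\int\phi_p(u_3)\ge0.
\]

\emph{Step 1: values away from one.}
Consider a step with $q_{k-1}<\infty$, and let $\beta=1-2/q_{k-1}$. By
\eqref{eq:weighted},
\[
 \int\phi_{q_{k-1}}(u_{k-1})-\int\phi_{q_k}(u_k)
 \ge\int\Lambda(u_{k-1},u_k),
\]
where
\[
 \Lambda(v,u)=S(u^2)
 +\bigl[(1-\beta)v^{q_{k-1}}+\beta u^2-u^{2\beta}v^2\bigr].
\]
By Young's inequality and Lemma~\ref{lem:scalar}, this continuous function
is positive except at $(1,1)$. It is also at least
$c(v^{q_{k-1}}+u^{q_k})-C$, since $q_k>2$. The deficits of these steps add
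up to at most $\mathcal E$; for $q=\infty$ this uses $\|f_1\|_4\le1$.
Therefore, for each $\eta>0$,
\begin{equation}\label{eq:tails}
 \int_{\{|u_k-1|>\eta\}}(1+u_k)^{q_k}\le C_\eta\,\mathcal E,
 \qquad 0\le k\le3.
\end{equation}

\emph{Step 2: values near one.}
Orthogonality gives $\int u_3^2=\int f\bar f_3\le\int u_0u_3$. Hence
\[
 \int L\le\mathcal E,\qquad
 L=\phi_q(u_0)-\phi_p(u_3)-2u_3(u_0-u_3).
\]
At $u_0=1+a$, $u_3=1+b$, the function $L$ equals
\[
 (q-1)a^2-2ab+(3-p)b^2
\]
up to third-order terms; for $q=\infty$ only the last summand occurs. This
form is positive definite because $p<r$. Choose $\eta$ so that $L\ge cb^2$
when $|a|,|b|\le\eta$. On the complementary set, \eqref{eq:tails} bounds
the integrals of $|L|$ and $(1+u_3)^p$. We conclude that
\begin{equation}\label{eq:gap}
 \int(u_3-1)^2(1+u_3)^{p-2}\le C\mathcal E.
\end{equation}
In particular,
\[
 \|f_2-f_3\|_2^2=\int(u_2^2-u_3^2)\le1-\int u_3^2
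 =\mathcal E+\int(\phi_p-\phi_2)(u_3)\le C\mathcal E,
\]
and hence also $\int(u_2-1)^2\le C\mathcal E$.

\emph{Step 3: a higher moment.}
Apply \eqref{eq:weighted} to the third projection with the larger
parameter $\beta=r/2-1$. It gives
$\int J(u_2,u_3)\le\int(u_2^2-u_3^2)\le C\mathcal E$, where
\[
 J(v,u)=\phi_r(u)+\beta u^2+1-\beta-u^{r-2}v^2+v^2-u^2.
\]
The function $J$ and its gradient vanish at $(1,1)$, and Young's
inequality gives $J\ge cu^r-C(1+v^r)$. Thus, for a sufficiently large
fixed $M$ and new constants,
\[
 cu^r\mathbf 1_{\{u>M\}}\le J(v,u)
 +C\bigl((u-1)^2+(v-1)^2+v^r\mathbf 1_{\{v>2\}}\bigr).
\]
By Step 2 and \eqref{eq:tails} with $k=2$, the right side has integral at
most $C\mathcal E$. So \eqref{eq:gap} remains true with $r$ in place of
$p$.

Finally, for $p\le m\le(p+r)/2$ and $u\ge0$,
\[
 \partial_m\phi_m(u)=2\int_1^ut^{m-1}\log t\,dt\le C(u-1)^2(1+u)^{r-2}.
\]
It follows that
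$\int\phi_{p+\varepsilon}(u_3)\le(C\varepsilon-1)\mathcal E\le0$ for some
$\varepsilon>0$ depending only on $q$. This proves (ii).

\subsection{The lower bound in high dimensions}
We now keep the exponent fixed during the iteration. The error in each
step will be quadratic in $\beta$, by \eqref{eq:Kbound}.

Let $\|f\|_\infty\le1$, $\beta=1/(16\sqrt d)$, and $p=2+2\beta$. Let
$\Theta$ be the convex function on $[0,\infty)$ with $\Theta(1)=0$ and
$\Theta'(\xi)=\max\{\xi,1\}^\beta$. Put
\[
 T_k=\int\Theta(|f_k|^2),\qquad \delta_k=1-\|f_k\|_2^2,\qquad
 \delta=\delta_d.
\]
Then $T_0=-\delta_0\le0$, and $\|f_j-f_k\|_2^2=\delta_k-\delta_j$ for
$j\le k$.

Write $U=f_k$, $Y=f_{k-1}-f_k$, and $D=\max\{|U|^2,1\}$. Inequality
\eqref{eq:covK} with $N=-\bar UY/2$ gives
\[
 -\Rea\int D^\beta\bar UY\le\frac14\int D^\beta|Y|^2+\int K(D).
\]
By convexity of $\Theta$,
\begin{equation}\label{eq:step}
 T_{k-1}-T_k\ge\int D^\beta(2\Rea\bar UY+|Y|^2)
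 \ge\frac{\delta_k-\delta_{k-1}}2-2\int K(D).
\end{equation}
Since $(|U|-1)_+\le|f_k-f|$, estimate \eqref{eq:Kbound} shows that
\[
 \int K(D)\le3\beta^2\int\bigl(\Theta(|U|^2)-|U|^2+1+(|U|-1)_+^2\bigr)
 \le3\beta^2(T_k+2\delta_k).
\]
For $Z_k=T_k+\delta_k/2+3\delta/2$, inequality \eqref{eq:step} therefore
implies $(1-6\beta^2)Z_k\le Z_{k-1}$. As $Z_0\le3\delta/2$,
\[
 T_d+2\delta=Z_d\le\frac{3\delta}{2(1-6d\beta^2)}\le\frac85\delta.
\]

It remains to replace $\Theta$ by a power. For $u\ge1$ we have
$\phi_p(u)=\Theta(u^2)$, while for $0\le u\le1$,
\[
 \phi_p(u)-\Theta(u^2)=\int_{u^2}^1(1-t^\beta)\,dt
 \le\beta(1-u^2+2u^2\log u)\le3\beta(1-u)^2.
\]
Also $\int(1-|f_d|)^2\le2\int(1-|f|)^2+2\|f-f_d\|_2^2\le2\delta$. Hence
\[
 \int\phi_p(|f_d|)\le T_d+6\beta\delta
 \le\Bigl(-\frac25+\frac38\Bigr)\delta\le0.
\]
Thus $\pp_d(\infty)\ge p=2+1/(8\sqrt d)$. Interpolation with the $L^2$
contraction gives a contraction from $L^q$ to $L^{p_q}$, where
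$\frac12-\frac1{p_q}=(1-\frac2q)(\frac12-\frac1p)$. Since
$p_q/p\ge16/17$, we obtain the lower bound in (iii).

\subsection{The upper bound in high dimensions}
Random translations, a device going back to Stein \cite{Stein}, turn
contractivity into an estimate that can be tested on tensor powers.

\begin{lemma}\label{lem:translate}
Let $2<p\le4$, and suppose that $P=P^{(d)}$ is a contraction from
$L^\infty$ to $L^p$. Then
\[
 \|Pg\|_p^p\le2^{11}\|g\|_\infty^{p-2}\|g\|_2^2,\qquad g\in L^\infty(\T^d).
\]
\end{lemma}
\begin{proof}
Assume $\|g\|_\infty=1$ and put $n=\lfloor\|g\|_2^{-2}\rfloor$. Let
$g_j(z)=\varepsilon_jg(w_jz)$, where the signs $\varepsilon_j$ and the
points $w_j\in\T^d$ are independent and uniform. Define
\[
 F_0=0,\qquad F_j=F_{j-1}+d_j,\qquad
 d_j=\mathbf 1_{\{|F_{j-1}|\le2\}}\,g_j\qquad(1\le j\le n).
\]
Then $|F_j|\le3$ and $\mathbb E|F_j(z)|^2\le n\|g\|_2^2\le1$. The
probability $c_j$ that $|F_{j-1}(z)|\le2$ is therefore at least $3/4$, and
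it does not depend on $z$. Conditioning on $(\varepsilon_j,w_j)$ replaces
$d_j$ by $c_jg_j$, so $\mathbb E\|Pd_j\|_p^p\ge(3/4)^p\|Pg\|_p^p$.

The functions $Pd_j$ are martingale differences. The map taking a
martingale to its difference sequence has norm at most one from $L^2$ to
$\ell^2(L^2)$, and at most two from $L^\infty$ to $\ell^\infty(L^\infty)$.
By interpolation,
\[
 n(3/4)^p\|Pg\|_p^p\le2^{p-2}\,\mathbb E\|PF_n\|_p^p\le2^{p-2}3^p.
\]
Now use $1/n\le2\|g\|_2^2$.
\end{proof}

We have $\pp_d(q)\le\pp_d(\infty)\le4$. Suppose that $p=2+2\beta$, with
$0<\beta\le1$, satisfies the hypothesis of the lemma. We must bound
$\beta\sqrt d$. All constants below are absolute.

Let $U=1+z/2$ on the circle. The binomial series gives
\[
 \int|U|^{p-2}Uz
 =\sum_{j\ge0}\binom{1+\beta}j\binom\beta{j+1}2^{-2j-1}
 \ge\frac\beta2-\beta\sum_{j\ge1}2^{-2j-1}=\frac\beta3.
\]
Hence $\|U-t\bar z\|_p^p\le\|U\|_p^p-p\beta t/3+Ct^2$ for $0\le t\le1/4$.
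Take $t$ to be a small absolute multiple of $\beta$, and put
$\psi=U-t\bar z$. Then $1/4\le|\psi|\le7/4$ and
$\|U\|_p\ge e^{c\beta^2}\|\psi\|_p$. The product
$f(z)=\prod_{k=1}^d\psi(z_k)$ satisfies
\begin{equation}\label{eq:tensor}
 \|P^{(d)}f\|_p\ge e^{c\beta^2d}\|f\|_p.
\end{equation}

Let $\mu$ be the probability measure with density $|f|^p/\|f\|_p^p$, and
let $H=\log|f|-\int\log|f|\,d\mu$. Under $\mu$, this is a sum of $d$
independent centered variables, each ranging in an interval of length less
than $2$. Hoeffding's inequality gives $\mu(\pm H\ge y)\le e^{-y^2/(2d)}$
for $y\ge0$. For $j\in\mathbb Z$ put
$g_j=f\mathbf 1_{\{j\le\beta H<j+1\}}$. Then
$\|g_j\|_\infty^{p-2}\|g_j\|_2^2\le e^2\|g_j\|_p^p$, and
Lemma~\ref{lem:translate} yields
\[
 \|P^{(d)}f\|_p\le C\sum_{j\in\mathbb Z}\|g_j\|_p
 \le2C\|f\|_p\sum_{j\ge0}e^{-j^2/(8\beta^2d)}
 \le C'(1+\beta\sqrt d)\|f\|_p.
\]
Comparison with \eqref{eq:tensor} bounds $\beta\sqrt d$ by an absolute
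constant. This completes the proof of Theorem~\ref{thm:torus}. \qed

\appendix
\section{Structural inputs}\label{app}
We use the multiplicativity and adjoint invariance of $\Det$ \cite{FK},
and H\"older's inequality $\|xy\|_p\le\|x\|_a\|y\|_b$ for all positive
exponents with $1/p=1/a+1/b$ \cite{FaK}. For a maximal subdiagonal algebra
we use the following three known facts.
\begin{enumerate}
\item[(A1)] $\Det(\Phi b)\le\Det b$ for every $b\in\B$
\cite{Arveson,Labuschagne}.
\item[(A2)] For $1<q<\infty$, the space $\B+\B_0^*$ is dense in $L^q(\M)$,
and $P$ extends to a bounded operator there \cite{Rand}. Its adjoint for
the pairing $\tau(y^*x)$ is $P$ on $L^{q'}(\M)$.
\item[(A3)] For every positive $g\in\M$ there are $a_n\in\B$ with
$\Rea a_n\ge0$ and $\Rea a_n\to g$ in $L^2(\M)$. This is the resolvent
regularization of the analytic completion of $g$ in \cite{Rand}; a proof
is also given in \cite[Appendix~D]{Long}.
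\end{enumerate}
On the circle these reduce to Jensen's inequality, the theorem of
M.~Riesz, and approximation by Fej\'er means.

\section*{Declaration of AI use}
This manuscript, including its proofs, was produced by an AI system.

\end{document}
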